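\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand\RR{{\mathbb R}}
\newcommand\cE{{\mathcal E}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cP{{\mathcal P}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\cV{{\mathcal V}}
\newcommand\pP{{\bf P}}
\newcommand\sA{{\mathsf A}}
\newcommand\sB{{\mathsf B}}
\newcommand\se{{\mathsf e}}
\newcommand\sn{{\mathsf n}}
\newcommand\one{{\bf 1}}
\newcommand\eps{{\varepsilon}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\dd{\,\mathrm{d}}
\def\p{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

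\begin{document}

\title[Failure of the Navier-Stokes limit]{Incompressible Navier-Stokes Limit from the Boltzmann Equation: Failure of Convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The incompressible Navier-Stokes limit of the forced Boltzmann equation need not exist. For hard spheres and hard cutoff potentials in the whole space, we construct a force in $L^1_tL^2_x$, independent of the Knudsen number, for which no family of renormalized solutions starting from equilibrium converges. Along a geometric sequence of Knudsen numbers the gas follows several different Leray solutions, in any prescribed order. The main ingredients are a force with several stable self-similar Leray solutions, and a Boussinesq limit through which the Knudsen number chooses among them.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Boltzmann Equation with a Force}
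Suppose that a gas fills $\RR^3$, is in equilibrium at time zero, and is set in motion by a force $f(t,x)$. In the Navier-Stokes scaling its distribution function $F(t,x,v)\ge0$ solves
\begin{equation}\label{BE}
\begin{cases}
\p_tF+\frac1\eps v\cdot\nabla_xF+\eps f\cdot\nabla_vF=\frac1{\eps^2}\mathcal Q(F,F),\\
F|_{t=0}=\mu:=(2\pi)^{-3/2}e^{-|v|^2/2}.
\end{cases}
\end{equation}
The parameter $\eps$ is the Knudsen number, and
\[
\mathcal Q(F,F)=\int_{\RR^3}\int_{\mathbb S^2}B\,(F'F'_*-FF_*)\dd\sigma\dd v_*,\qquad
v',\,v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .
\]
Primes and stars indicate the velocity at which a function is evaluated. Throughout,
\begin{equation}\label{kernel}
B=|v-v_*|^\gamma\, b\Big(\frac{v-v_*}{|v-v_*|}\cdot\sigma\Big),\qquad 0\le\gamma\le1,\quad 0<\inf b\le\sup b<\infty,
\end{equation}
which includes hard spheres. Formally, $u_\eps=\eps^{-1}\int vF\dd v$ tends to a solution of
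\begin{equation}\label{NS}
\p_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \dv u=0,
\end{equation}
with $u|_{t=0}=0$. The question studied here is whether $u_\eps$ has a limit at all.

\subsection{Notations}
For functions of $v$ we put $\la\xi\ra=\int\xi\mu\dd v$ and $|\xi|_k^2=\la(1+|v|)^k\xi^2\ra$. Let $\mathrm dm=B\mu\mu_*\dd\sigma\dd v_*\dd v$, let $|\cdot|_m$ be the norm of $L^2(\mathrm dm)$, and let $[\xi]=\xi'+\xi'_*-\xi-\xi_*$. The linearized collision operator is given by $\la\zeta\cL\xi\ra=\frac14\int[\zeta][\xi]\dd m$. Its null space is $\cN=\mathrm{Span}\{1,v,|v|^2\}$. We write $\pP$ for the orthogonal projection of $L^2(\mu\dd v)$ onto $\cN$, and $\xi^\perp=\xi-\pP\xi$. With $\sA=v\otimes v-\frac13|v|^2I$, $\sB=\frac12(|v|^2-5)v$ and $\hat\zeta=\cL^{-1}\zeta\in\cN^\perp$, the transport coefficients are
\[
\nu=\tfrac1{10}\la\hat\sA:\sA\ra,\qquad\kappa=\tfrac2{15}\la\hat\sB\cdot\sB\ra .
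\]
The norm and inner product of $L^2(\RR^3_x)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. A subscript $\sigma$ marks spaces of divergence-free fields, $\cV=C^\infty_{c,\sigma}(\RR^3)$, and $\cP$ is the Leray projection.

We write $G=F/\mu$, $\rho_\eps=\eps^{-1}\la G-1\ra$, $u_\eps=\eps^{-1}\la vG\ra$ and $h(z)=z\log z-z+1$. The relative entropy is $H(F|F_1)=\iint h(F/F_1)F_1\dd x\dd v$, and
\[
H(F)=H(F|\mu),\qquad D(F)=\frac14\iint(G'G'_*-GG_*)\log\frac{G'G'_*}{GG_*}\dd m\dd x .
\]
A \emph{renormalized solution} on $I=[a,b]$ is a nonnegative $F\in C(I;L^1_{loc}(\RR^6))$ with $\sup_IH(F)+\int_ID(F)\dd t<\infty$ such that, in the sense of distributions,
\begin{gather}
\big(\p_t+\tfrac1\eps v\cdot\nabla_x+\eps f\cdot\nabla_v\big)\beta(G)=\eps f\cdot v\,G\beta'(G)+\eps^{-2}\beta'(G)\mu^{-1}\mathcal Q(F,F),\label{ren}\\
\eps\p_t\rho_\eps+\dv u_\eps=0,\label{mass}
\end{gather}
for all smooth $\beta$ on $[0,\infty)$ which are constant near infinity. We record the entropy inequality in a form that survives restriction to subintervals. A \emph{budget} for $F$ is a function $\cE_\eps$ such that
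\begin{equation}\label{budget}
\eps^{-2}H(F(t))\le\cE_\eps(t)=\cE_\eps(a)+\int_a^t\big\{(f,u_\eps)-\eps^{-4}D(F)\big\}\dd s,\qquad t\in I .
\end{equation}

A force $f\in C^\infty((0,T]\times\RR^3)$ is \emph{critical, of size $A$,} if
\begin{equation}\label{crit}
|f(t,x)|\le At^{-3/2},\qquad\supp f(t)\subset\{|x|\le A\sqrt t\}.
\end{equation}
Such a force belongs to $L^1(0,T;L^2)$. A \emph{solution of \eqref{BE}} is a renormalized solution on $[0,T]$ which satisfies $H(F(t))=O(\sqrt t)$ as $t\to0$, and the entropy inequality \eqref{budget} with $a=0$ and $\cE_\eps(0)=0$. The constant in $O(\sqrt t)$ may depend on $\eps$ and $F$. This rate is the scale invariant one, and it makes the work $(f,u_\eps)$ integrable at $t=0$ (Proposition \ref{entropy}). A \emph{Leray solution} is a weak solution $u\in C_w([0,T];L^2_\sigma)\cap L^2(0,T;H^1)$ of \eqref{NS} with $u(0)=0$ and $\frac12\|u(t)\|^2+\nu\int_0^t\|\nabla u\|^2\le\int_0^t(f,u)$.

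For $\ell>0$, \emph{rescaling by $\ell$} means replacing
\begin{equation}\label{scaling}
(\eps,F,f,u_\eps,\cE_\eps)\quad\text{by}\quad\big(\eps/\ell,\ F(\ell^2t,\ell x,v),\ \ell^3f(\ell^2t,\ell x),\ \ell u_\eps(\ell^2t,\ell x),\ \ell^{-1}\cE_\eps(\ell^2t)\big).
\end{equation}
This preserves \eqref{BE} and \eqref{NS}--\eqref{crit}. A force or a velocity field is \emph{self-similar with ratio $\Lambda$} if rescaling by $\Lambda$ leaves it unchanged.

\subsection{Main Theorems}
The first theorem says that the usual theory of the hydrodynamic limit applies to critical forces. The second says that the extraction of a subsequence in that theory cannot be avoided.

\begin{theorem}\label{thm1}
Assume \eqref{kernel}, and let $f$ be a critical force of size $A$ on $(0,T]$. For every $\eps>0$, problem \eqref{BE} has a solution. Every solution satisfies
\[
\eps^{-2}H(F(t))+\eps^{-4}\int_0^tD(F)\dd s\le C_A\sqrt t,
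\]
with $C_A$ depending only on $A$. Every sequence of solutions with $\eps\to0$ has a subsequence along which $u_\eps$ converges, in the sense of distributions, to a Leray solution.
\end{theorem}

\begin{theorem}\label{thm2}
Assume \eqref{kernel}. Let $N\ge2$, $W_1,\dots,W_N\in L^2_\sigma$ and $\delta>0$ be arbitrary. There exist $T>0$, a critical force $f_0$ on $(0,T]$, distinct Leray solutions $u^1,\dots,u^N\in C^\infty((0,T];H^\infty)$ for the force $f_0$ with
\[
\|u^i(T)-W_i\|<\delta,
\]
and constants $\eps_0,\lambda,c_0\in(0,1)$ with the following property.

For every sequence $(\omega_n)_{n\ge1}$ in $\{1,\dots,N\}$ there is a critical force $f=f_0-\nabla\Psi$, with $\|\nabla\Psi\|_{L^1(0,T;L^2)}<\delta$, such that whenever
\[
\Big|\frac{\eps_n}{\eps_0\lambda^n}-1\Big|\le c_0\qquad(n\ge1)
\]
and $F_n$ is any solution of \eqref{BE} with force $f$ and Knudsen number $\eps_n$, one has
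\begin{equation}\label{conv}
\eps_n^{-2}H\big(F_n(t)\,\big|\,\mu(v-\eps_nu^{\omega_n}(t,x))\big)\to0,\qquad u_{\eps_n}(t)-u^{\omega_n}(t)\to0\ \text{ in }L^1_{loc},
\end{equation}
for every $t\in(0,T]$. In particular, if $(\omega_n)$ is not eventually constant, then for no choice of solutions of \eqref{BE} does $u_\eps$ converge as $\eps\to0$, even in the sense of distributions.
\end{theorem}

Neither the initial state nor $f$ depends on $\eps$, and the conclusion covers all solutions. So it is not caused by a possible non-uniqueness at the kinetic level. For example, one can arrange that at time $T$ the gas is almost at rest for large even $n$, and has almost a prescribed velocity field for large odd $n$. The Knudsen numbers of each kind form a set of positive logarithmic density. Moreover, all the forces $f_0-\nabla\Psi$ define the same Navier-Stokes problem, since $\Psi$ is absorbed by the pressure. Thus no criterion which depends only on $\cP f$ and the velocity field can predict which Leray solution the gas follows.

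The theorem needs a force, which is singular at $t=0$, and the proof uses its gradient part. We do not decide whether convergence can fail for a divergence-free force, or for $f=0$ and fixed initial fluid fields in $L^2$.

\subsection{Historical Remarks}
The incompressible Navier-Stokes limit has been justified in two frameworks. In the framework of classical solutions, Bardos and Ukai \cite{BU} treated small data for hard cutoff potentials. Jiang, Xu and Zhao \cite{JXZ}, whose paper is our starting point, did so for general kernels with or without cutoff, producing the fluid solution from kinetic estimates alone. Expansions around a given smooth flow were justified in \cite{DEL,Guo}. Large data were reached, on the lifespan of the strong fluid solution, by Gallagher and Tristani \cite{GT} and by Carrapatoso, Gallagher and Tristani \cite{CGT}. External forces are considered in \cite{BDV}, and the Boussinesq regime in \cite{EML}. In this framework the limit is identified by the uniqueness of strong solutions of the fluid equations.

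The other framework is that of the renormalized solutions of DiPerna and Lions \cite{DL}. The program of Bardos, Golse and Levermore \cite{BGL}, continued by Lions and Masmoudi \cite{LiM}, was completed by Golse and Saint-Raymond \cite{GSR1,GSR2} and extended in \cite{LeM,Ars,ASR}. It gives Leray solutions for data of any size, but only along subsequences. Golse \cite{Golse} points out that it is not known whether different subsequences lead to the same Leray solution.

This question has become concrete because Leray solutions are not unique. Following the scenario of Jia and \v Sver\'ak \cite{JS} and using Vishik's unstable vortex \cite{Vishik}, Albritton, Bru\'e and Colombo \cite{ABC} proved non-uniqueness with zero datum and a force in $L^1_tL^2_x$ of the type \eqref{crit}. For the unforced equations see the preprints \cite{HWY,HQSZ}. In the spirit of Hilbert's sixth problem, one may then hope that the Boltzmann equation singles out the physical solution. Non-uniqueness of the limit problem does not rule this out, since it says nothing about which solutions are reached from fixed kinetic data. Theorem \ref{thm2} rules it out for the class of forces of \cite{ABC}. To our knowledge it is the first result of this kind for the Navier-Stokes limit of the Boltzmann equation. The closest analogues concern the lack of selection by vanishing diffusivity or viscosity \cite{CCS,BCCDS}.

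The difficulty is that at times $t\lesssim\eps^2$ the gas is far from equilibrium, and only the entropy inequality is available. Hence we cannot keep it near an unstable solution such as that of \cite{ABC}. We construct instead a self-similar force with $N$ self-similar solutions which are all \emph{stable}, even among weak solutions. The construction uses no unstable vortex. It rests on the fact that products of linearized Euler flows approximate, in operator norm, the exponential of any finite rank operator. The use of Lie brackets here comes from geometric control theory; see Agrachev and Sarychev \cite{AS}, and Bedrossian and Punshon-Smith \cite{BPS} for the Lie algebra of the linearized operators of Galerkin truncations. We then add potentials at the scales $\lambda^n$. The $n$th potential is negligible when $\eps\ll\eps_0\lambda^n$. When $\eps\approx\eps_0\lambda^n$ it creates a buoyancy force of order one, which erases the past and moves the gas into the basin of $u^{\omega_n}$.

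Section \ref{s2} contains the uniform entropy estimate and the existence of solutions. Section \ref{s3} derives the Boussinesq system and proves Theorem \ref{thm1}. The stable Leray solutions are built in Section \ref{s4}, and Theorem \ref{thm2} is proved in Section \ref{s5}.

\section{Uniform Estimate and Existence of Solutions}\label{s2}
\subsection{Preparations}
We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $\eps$. Three known results will be used.

\begin{proposition}\label{known}
{\rm(i)} $|\xi^\perp|_\gamma\lesssim|[\xi]|_m\lesssim|\xi|_\gamma$.

{\rm(ii)} If $y,S,S'\in L^2(\RR\times\RR^6)$ and $(\eps\p_t+v\cdot\nabla_x)y=S+\dv_vS'$, then for $\psi\in C_c^\infty(\RR^3_v)$
\[
\|\la\psi y\ra\|_{L^2_tH^{1/4}_x}\lesssim\|y\|_{L^2}+\|S\|_{L^2}+\|S'\|_{L^2}.
\]

{\rm(iii)} Fix $\eps>0$ and $f\in C_c^\infty([a,b]\times\RR^3)$. There is a renormalized solution with $F(a)=\mu$ and a budget vanishing at $a$. A sequence of renormalized solutions with $\sup H+\int D$ bounded has a subsequence converging, weakly in $L^1_{loc}$ at each time, to a renormalized solution. Both $H$ and $\int D$ are lower semicontinuous along it.
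\end{proposition}

Part (i) is the classical coercivity estimate for hard cutoff potentials; see \cite{GSR2}. Part (ii) is the averaging lemma of \cite{DL2}, after a dilation of time. Part (iii) is the DiPerna-Lions theory \cite{DL}, extended to force fields and to a Maxwellian at infinity in \cite{Lions1,Lions2}; see \cite[Section 4.1]{ASR}. The last reference is written for forces that do no work. The work only enters the entropy inequality. It is linear in $F$ and at most $C_\eps(1+H(F))$ by \eqref{Y1} below, so the entropy stays bounded and the inequality passes to weak limits.

Put $\se=\eps^{-2}\la h(G)\ra$. Young's inequality $zG\le h(G)+e^z-1$ gives, for every $\alpha>0$,
\begin{gather}
|\rho_\eps|+|u_\eps|\lesssim\sqrt\se+\eps\se,\qquad\la(1+|v|^2)G\ra\lesssim1+\eps^2\se,\label{Y1}\\
\la(1+|v|)G\ra\le\alpha\eps^2\se+C_\alpha,\qquad|u_\eps|^2\le2\la G\ra\se .\label{Y2}
\end{gather}
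For \eqref{Y1} take $z=\pm\min(\frac14,\eps\sqrt\se)\,\xi$ with $\xi=1,v_j,|v|^2$. For \eqref{Y2} take $z=(1+|v|)/\alpha$, and then $z=p\cdot v-\frac12|p|^2$ with $p=\la vG\ra/\la G\ra$.

\subsection{Entropy Estimate}
Gronwall's lemma is not available at $t=0$, because $\|f(t)\|_{L^\infty}$ need not be integrable. We use instead that little mass can reach the support of $f(t)$.

\begin{proposition}\label{entropy}
Let $f$ be critical of size $A$, let $\eps>0$, and let $F$ solve \eqref{BE}. Then
\begin{equation}\label{work}
\int_0^t|(f,u_\eps)|\dd s\le C_A\sqrt t .
\end{equation}
Suppose in addition that $T\ge1$, and that \eqref{crit} holds with $A_0$ in place of $A$ for $t_0\le t\le1$, where $C_At_0^{1/4}\le1$. Then $\cE_\eps(1)\le C'_{A_0}$, a constant depending only on $A_0$.
\end{proposition}

\begin{proof}
Let $p=\frac12$ and $t\le T$, or $p=\frac14$ and $t\le1$. Let $Y<\infty$ be the supremum of $t^{-p}\eps^{-2}H(F(t))$ over this range. Fix $t$ and $K\ge A$, and put $R=K\sqrt t$. Let $M(s)=\int\chi^2(x/R)\la G(s)\ra\dd x$, where $\chi\in C_c^\infty$ equals $1$ on the unit ball. By \eqref{mass} and \eqref{Y2}, $|M'(s)|\lesssim R^{-1}(M(s)Ys^p)^{1/2}$. Also $M(0)\lesssim R^3$. Hence
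\[
M(t)^{1/2}\lesssim K^{3/2}t^{3/4}+K^{-1}Y^{1/2}t^{(1+p)/2}.
\]
Using \eqref{Y2} again, we obtain, with an absolute constant $C$,
\begin{equation}\label{work2}
|(f,u_\eps)(t)|\le At^{-3/2}(2M(t)Yt^p)^{1/2}\le CA\big(K^{3/2}Y^{1/2}+K^{-1}Y\big)t^{p-1}.
\end{equation}
For $p=\frac12$, \eqref{budget} gives $Y\le2CA(K^{3/2}Y^{1/2}+K^{-1}Y)$. Taking $K$ large bounds $Y$ in terms of $A$, and \eqref{work} follows.

For the second assertion take $p=\frac14$. By \eqref{work}, the work done before time $\min(t,t_0)$ is at most $t^{1/4}$. After time $t_0$, \eqref{work2} holds with $A_0$ and any $K\ge A_0$. Thus both $Y$ and $\cE_\eps(1)$ are at most $1+4CA_0(K^{3/2}Y^{1/2}+K^{-1}Y)$, and we conclude in the same way.
\end{proof}

\subsection{Existence}\label{exist}
Multiply $f$ by a smooth function of $t$ with values in $[0,1]$, equal to $0$ for $t\le1/k$ and to $1$ for $t\ge2/k$. Proposition \ref{known}(iii) gives solutions $F_k$ for these forces, equal to $\mu$ for $t\le1/k$. They satisfy \eqref{work} uniformly in $k$. A subsequence converges on each $[a,T]$, $a>0$, to a renormalized solution $F$ with $H(F(t))\le C_A\eps^2\sqrt t$. The work on $[a,t]$ converges by \eqref{Y1}, and the work on $[0,a]$ is uniformly $O(\sqrt a)$. Hence $F$ solves \eqref{BE}. Together with \eqref{work}, this proves the first two assertions of Theorem \ref{thm1}.

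\section{Limit to the Boussinesq Equations}\label{s3}

We need the theorem of Golse and Saint-Raymond with an additional potential force of size $1/\eps$, and with information on the budget. We give a full proof. Its scheme is that of \cite{BGL,GSR2}, and the acoustic waves are treated as in \cite{LiM0}.

\begin{proposition}\label{limit}
Let $I=[a,b]$, $f\in C_c^\infty(I\times\RR^3)$ and $\Phi_0\in C_c^\infty((a,b)\times\RR^3)$. Along a sequence $\eps\to0$, let $c_\eps\to c$, $\Phi_\eps=c_\eps\Phi_0$ and $\Phi=c\Phi_0$. Let $F_\eps$ be renormalized solutions on $I$ for the forces $f-\eps^{-1}\nabla\Phi_\eps$, with budgets such that $\cE_\eps(a)$ is bounded. Then there are a subsequence and a weak solution $(u,\theta)\in C_w(I;L^2)\cap L^2(I;H^1)$ of
\begin{equation}\label{OB}
\begin{cases}
\p_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f+\theta\nabla\Phi,\qquad\dv u=0,\\
(\p_t+u\cdot\nabla)(\theta+\frac25\Phi)=\kappa\Delta\theta,
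\end{cases}
\end{equation}
such that $u_\eps\to u$ in distributions, and $(u_\eps(t),W)\to(u(t),W)$ for all $t\in I$ and $W\in H^2_\sigma$. Moreover, the function
\[
\cK(t)=\lim\cE_\eps(a)+\int_a^t\big\{(f+\theta\nabla\Phi,u)-\nu\|\nabla u\|^2\big\}\dd s
\]
satisfies
\begin{gather}
\tfrac12\|u(t)\|^2+\tfrac54\|\theta(a)\|^2\le\cK(t),\qquad t\in I,\label{K1}\\
\limsup\cE_\eps(b)\le\cK(b)+\tfrac54\big(\|\theta(b)\|^2-\|\theta(a)\|^2\big).\label{K2}
\end{gather}
If $\Phi=0$, then $\|\theta(b)\|\le\|\theta(a)\|$.
\end{proposition}

In this section ``locally'' means on $I\times K$ for every compact $K\subset\RR^3$. The symbol $o(1)$ denotes a term tending to zero locally in $L^1$. In the conservation laws it may also contain the $x$-divergence of such a term. The acceleration $E=\eps f-\nabla\Phi_\eps$ is uniformly bounded.

\subsection{Microscopic Estimates}
By \eqref{mass}, the modified budget $\tilde\cE_\eps=\cE_\eps+(\Phi_\eps,\rho_\eps)+\frac12\|\Phi_\eps\|^2$ satisfies
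\begin{equation}\label{modif}
\tilde\cE_\eps(t)=\cE_\eps(a)+\int_a^t\big\{(f,u_\eps)+(\p_t\Phi_\eps,\rho_\eps+\Phi_\eps)-\eps^{-4}D(F_\eps)\big\}\dd s .
\end{equation}
With $Y=\sup_I\eps^{-2}H(F_\eps)$, this and \eqref{Y1} give $Y+\eps^{-4}\int_ID\lesssim1+\sqrt Y+\eps Y$. So the left side is bounded.

Fix a smooth $\beta$ with $0\le\beta'\le1$, $\beta(z)=z-1$ for $z\le\frac94$, and $\beta'(z)=0$ for $z\ge3$. Dropping the index $\eps$, put
\[
g=\frac2\eps(\sqrt G-1),\qquad\tilde g=\frac{\beta(G)}\eps,\qquad q=\frac{\sqrt{G'G'_*}-\sqrt{GG_*}}{\eps^2}.
\]
Note that $G>\frac94$ if and only if $\eps g>1$, and that $|\tilde g|\lesssim\min(|g|,\eps^{-1})$. We have $(\sqrt z-1)^2\le h(z)$ and $4(\sqrt y-\sqrt z)^2\le(y-z)\log(y/z)$. Therefore
\begin{equation}\label{bounds}
|g|_0^2\le4\se,\qquad\sup_I\int\se\dd x+\int_I\int|q|_m^2\dd x\dd t\lesssim1 .
\end{equation}
Equation \eqref{ren} reads
\begin{equation}\label{eqg}
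\begin{gathered}
\mathcal T\tilde g:=(\eps\p_t+v\cdot\nabla_x+\eps E\cdot\nabla_v)\tilde g=S+E\cdot v\,G\beta'(G),\\
S=\beta'(G)\iint q\,\big(2\sqrt{GG_*}+\eps^2q\big)B\mu_*\dd\sigma\dd v_* .
\end{gathered}
\end{equation}

Let $w^{(r)}$ be the mollification of $w$ in $x$ at scale $r$. Call a sequence $w_\eps(t,x)$ \emph{spatially compact} if it is bounded in $L^\infty(I;L^2)$ and $\lim_{r\to0}\limsup_{\eps\to0}\|w_\eps-w_\eps^{(r)}\|_{L^2(I\times K)}=0$ for all compact $K$. In that case $w_\eps^2$ is locally equi-integrable, because $w_\eps^{(r)}$ is bounded in $L^\infty$ for each $r$.

\begin{lemma}\label{compact}
If $|\psi|_0<\infty$, then $\la\psi\tilde g\ra$ and $\la\psi|\tilde g|\ra$ are spatially compact.
\end{lemma}

\begin{proof}
By \eqref{bounds} we may assume $\psi\in C_c^\infty$ and disregard short time intervals at the ends of $I$. Let $y=\chi\tilde g$ or $y=\chi|\tilde g|$, where $\chi\in C_c^\infty((a,b)\times\RR^6)$. Recall that $\mathcal T|\tilde g|=\mathrm{sgn}(\tilde g)\mathcal T\tilde g$. Put $\bar q^{\,2}=\iint q^2B\mu_*\dd\sigma\dd v_*$. By \eqref{Y2}, on the support of $\chi$,
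\[
|S|\lesssim C_\alpha\bar q+\sqrt\alpha\,\eps\sqrt\se\,\bar q+\eps^2\bar q^{\,2}.
\]
Hence $(1+\mathcal T)y=S_1+S_2$, with $\|S_1\|_{L^1}\lesssim\eps(\sqrt\alpha+\eps)$ and $\|S_2\|_{L^2}\le C_\alpha$.

Extend $E$ smoothly and boundedly to all times. The flow of $\mathcal T$ preserves Lebesgue measure, so integration along it gives $y=y_1+y_2$, where $(1+\mathcal T)y_p=S_p$ and $\|y_p\|_{L^p}\le\|S_p\|_{L^p}$. Since
\[
(\eps\p_t+v\cdot\nabla_x)y_2=S_2-y_2-\dv_v(\eps Ey_2),
\]
Proposition \ref{known}(ii) bounds $\la\psi y_2\ra$ in $L^2_tH^{1/4}_x$ by $C_\alpha$.

Now $|\la\psi y\ra|\le C/\eps$. Let $w$ be $\la\psi y_2\ra$ truncated at the levels $\pm C/\eps$. Then $w$ is still bounded in $L^2_tH_x^{1/4}$ by $C_\alpha$, and
\[
\|\la\psi y\ra-w\|^2_{L^2_{t,x}}\le\frac{2C}\eps\|\la\psi y_1\ra\|_{L^1_{t,x}}\lesssim\sqrt\alpha+\eps .
\]
As $\alpha$ is arbitrary, the lemma follows.
\end{proof}

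\begin{lemma}\label{relax}
The function $\sn=|q|_m+|g|_0^2$ is locally equi-integrable, and
\begin{equation}\label{r1}
|g^\perp|_0\lesssim\eps\sn,\qquad|\one_{\eps g>1}|_0\lesssim\min(1,\eps^2\sn).
\end{equation}
For every $k\ge0$,
\begin{equation}\label{r2}
|g^\perp|_\gamma+|\tilde g-g|_\gamma+|g\one_{\eps g>1}|_\gamma+\eps^{-1}|\one_{\eps g>1}|_k\to0\quad\text{locally in }L^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $\eta>0$ let $X_\eta=\{(t,x):\eps|g|_0>\eta\}$, a set of measure $O(\eps^2)$. We first show that
\begin{equation}\label{bad}
\one_{X_\eta}|g|_\gamma^2=o(1).
\end{equation}
Since $(\sqrt z-1)^2\le\alpha h(z)+C_\alpha|\beta(z)|$, we have $|g|_0^2\le4\alpha\se+C_\alpha\eps^{-1}\la|\tilde g|\ra$. Choose a cutoff $0\le\psi(v)\le1$, equal to $1$ on a ball so large that $C_\alpha\eps^{-1}\la(1-\psi)|\tilde g|\ra\le\eta^2/(2\eps^2)$. On $X_\eta$ we have $\eps^{-1}\le|g|_0/\eta$, and so
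\[
|g|_0^2\le16\alpha\se+C_{\alpha,\eta}\la\psi|\tilde g|\ra^2\quad\text{on }X_\eta .
\]
The last term is locally equi-integrable and $\alpha$ is arbitrary. Hence $\one_{X_\eta}|g|_0^2=o(1)$. By \eqref{Y1}, $|g|_2^2\lesssim\eps^{-2}+\se\le C_\eta\se$ on $X_\eta$. Since $|g|_\gamma^2\le|g|_0|g|_2$, we get \eqref{bad}.

Next we use the identity
\begin{equation}\label{id}
\eps^{-1}[g]=2q-\tfrac12(g'g'_*-gg_*).
\end{equation}
As $B\lesssim(1+|v|)^\gamma+(1+|v_*|)^\gamma$, Proposition \ref{known}(i) gives $|g^\perp|_\gamma\lesssim\eps|q|_m+\eps|g|_0|g|_\gamma$. Here $|g|_\gamma$ is finite almost everywhere and $|g|_\gamma\lesssim|g|_0+|g^\perp|_\gamma$. Thus, for all small $\eta$,
\begin{equation}\label{good}
|g^\perp|_\gamma\lesssim\eps\sn\le\eps|q|_m+\eta|g|_0\quad\text{outside }X_\eta .
\end{equation}
Both $|\tilde g-g|$ and $|g|\one_{\eps g>1}$ are $\lesssim|g|\min(1,\eps|g|)$. This is a $2$-Lipschitz function of $g$, so its norm $|\cdot|_\gamma$ is $\lesssim|g^\perp|_\gamma+\eps|g|_0^2$. Using \eqref{bad} on $X_\eta$ and \eqref{good} outside, and then letting $\eta\to0$, we obtain the convergence of the first three terms in \eqref{r2}. In particular $|g-\pP\tilde g|_0^2=o(1)$, so $\sn$ is locally equi-integrable by Lemma \ref{compact}.

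For a fixed small $\eta$, the first bound in \eqref{r1} is \eqref{good} outside $X_\eta$, and it is trivial on $X_\eta$. The second follows from $\one_{\eps g>1}\le(2\eps\pP g)^4+(2\eps g^\perp)^2$. Finally, by H\"older's inequality,
\[
\eps^{-2}|\one_{\eps g>1}|_k^2\lesssim\eps^{-2}|\one_{\eps g>1}|_0^{3/2}\lesssim\sn\,\min(1,\eps^2\sn)^{1/2}.
\]
This is $o(1)$ by equi-integrability.
\end{proof}

\subsection{Macroscopic Estimates}
For a polynomial $\xi$ put $\xi_\eps=\xi\,\chi(v/|\log\eps|)$, where $\chi\in C_c^\infty$ equals $1$ on the unit ball. Replacing $\xi$ by $\xi_\eps$ in a Gaussian integral against a bounded function makes an error smaller than any power of $\eps$.

\begin{lemma}\label{laws}
For $\xi\in\cN$, and for every component $\zeta$ of $\sA$ or $\sB$,
\begin{gather}
\p_t\la\xi_\eps\tilde g\ra+\eps^{-1}\dv\la v\xi\tilde g\ra=E\cdot\la(\eps^{-1}+\tilde g)\nabla_v\xi\ra+o(1),\label{cons}\\
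\eps^{-1}\la\zeta\tilde g\ra=\tfrac12\la\zeta(\pP g)^2\ra+\tfrac12\int[\hat\zeta]q\dd m+o(1).\label{flux}
\end{gather}
\end{lemma}

\begin{proof}
Integrate \eqref{eqg} against $\eps^{-1}\xi_\eps\mu$. We have $G\beta'(G)=1+\eps\tilde g+O(\one_{\eps g>1})$ and $\la v\xi\ra=\la\nabla_v\xi\ra$. In view of \eqref{r2}, \eqref{cons} reduces to
\[
\eps^{-1}\la\xi_\eps S\ra=\eps^{-3}\int\xi_\eps\beta'(G)(G'G'_*-GG_*)\dd m=o(1).
\]
Let $\Omega$ be the set of collisions where $G,G_*,G',G'_*$ are all at most $\frac94$. On $\Omega$ we have $\beta'(G)=1$ and we may replace $\xi_\eps$ by $\xi$. The integral over $\Omega$ then vanishes by the symmetries of $\mathrm dm$. Since $\sqrt{G_*}\le\frac32+\eps g_*\one_{\eps g_*>1}$, the contribution of $\Omega^c$ is
\[
\lesssim\eps|\log\eps|^2|q|_m^2+|q|_m\big(\eps^{-1}|\xi\one_{\Omega^c}|_m+|g\one_{\eps g>1}|_\gamma\big).
\]
By the same symmetries, $|\xi\one_{\Omega^c}|_m\lesssim|\one_{\eps g>1}|_5$. So \eqref{bounds} and \eqref{r2} prove \eqref{cons}.

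For \eqref{flux}, we first claim that $\eps^{-1}\la\zeta(\tilde g-g)\ra=\frac14\la\zeta(\pP g)^2\ra+o(1)$. Where $\eps g\le1$ we have $\eps^{-1}(\tilde g-g)=\frac14g^2$ and
\[
|g^2-(\pP g)^2|\le|g^\perp||\pP g|+\eps^{-1}|g^\perp|\min(2,\eps|g|).
\]
Where $\eps g>1$ we have $|\tilde g-g|\lesssim|g|$. By H\"older's inequality and \eqref{r1}, the error in the claim is therefore
\[
\lesssim|g^\perp|_0|g|_0+\sn\min(1,\eps|g|_0)^{1/2}+\eps^{-1}|g|_0|\one_{\eps g>1}|_6+\sn\min(1,\eps^2\sn).
\]
Each term is $o(1)$ by Lemma \ref{relax}.

Second, $\la\zeta g\ra=\frac14\int[\hat\zeta][g]\dd m$, and we insert \eqref{id}. By \eqref{r2} we may replace $g$ by $p=\pP g$ in the quadratic term. Squaring $p'+p'_*=p+p_*$ gives $2(p'p'_*-pp_*)=-[p^2]$. Hence
\[
\eps^{-1}\la\zeta g\ra=\tfrac12\int[\hat\zeta]q\dd m+\tfrac14\la\zeta p^2\ra+o(1).
\]
Adding the two relations gives \eqref{flux}.
\end{proof}

\subsection{The Limiting Equations}
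We now prove Proposition \ref{limit}. Let $\tilde\rho,\tilde u,\tilde\theta$ be the moments $\la\xi_\eps\tilde g\ra$ for $\xi=1,v,\frac13|v|^2-1$. They are spatially compact, and they differ from the corresponding moments of $g$ by terms tending to zero locally in $L^2$. Moreover,
\begin{equation}\label{true}
|\tilde\rho-\rho_\eps|+|\tilde u-u_\eps|\lesssim\eps|\log\eps|\,\se+\eps .
\end{equation}
To see this, use $|G-1-\beta(G)|\lesssim h(G)$ for $|v|\le|\log\eps|$, and $(1+|v|)G\le h(G)+e^{1+|v|}$ otherwise. Along a subsequence, $\cE_\eps(a)$ converges, and weakly in $L^2$
\[
q\rightharpoonup q_0,\qquad\tilde g\rightharpoonup g_0=\rho+u\cdot v+\tfrac12\theta(|v|^2-3).
\]

\smallskip\noindent{\bf Constraints and dissipation.}
Since $|g|_\gamma$ is locally bounded in $L^2$, we have $|\beta'(G)\sqrt{GG_*}-1|_m^2=o(1)$. So \eqref{eqg} gives $v\cdot\nabla(g_0+\Phi)=2\iint q_0B\mu_*\dd\sigma\dd v_*$. By the symmetries of $q_0$,
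\begin{equation}\label{q0}
\int[\xi]q_0\dd m=-2\la\xi\,v\cdot\nabla(g_0+\Phi)\ra\qquad\text{whenever }|\xi|_\gamma<\infty .
\end{equation}
Taking $\xi\in\cN$ yields $\dv u=0$ and $\nabla(\rho+\theta+\Phi)=0$. Thus $\rho+\theta+\Phi=0$, and $v\cdot\nabla(g_0+\Phi)=\sA:\nabla u+\sB\cdot\nabla\theta$. By isotropy,
\begin{equation}\label{visc}
\tfrac12\int[\hat\sA]q_0\dd m=-\nu(\nabla u+\nabla u^T),\qquad\tfrac12\int[\hat\sB]q_0\dd m=-\tfrac52\kappa\nabla\theta .
\end{equation}
In particular $u,\theta\in L^2(I;H^1)$. For $\xi=\hat\sA:\nabla u+\hat\sB\cdot\nabla\theta$, \eqref{q0} and the Cauchy-Schwarz inequality give $|q_0|_m^2\ge\la\xi\cL\xi\ra$. Therefore
\begin{equation}\label{diss}
\liminf\eps^{-4}\int_a^tD(F_\eps)\dd s\ge\int_a^t\big\{\nu\|\nabla u\|^2+\tfrac52\kappa\|\nabla\theta\|^2\big\}\dd s .
\end{equation}

\smallskip\noindent{\bf The equations of $u$ and $\theta$.}
Put $\pi=\tilde\rho+\tilde\theta+\Phi_\eps$ and $\tilde s=\frac35\tilde\theta-\frac25\tilde\rho$. Computing the Gaussian integrals in Lemma \ref{laws}, we get
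\begin{gather}
\p_t\tilde u+\frac{\nabla\pi}\eps+\dv\Big(\tilde u\otimes\tilde u-\frac{|\tilde u|^2}3I+\frac12\int[\hat\sA]q\dd m\Big)=f-\tilde\rho\nabla\Phi+o(1),\label{mom}\\
\p_t\tilde s+\dv\Big(\tilde u\tilde\theta+\frac15\int[\hat\sB]q\dd m\Big)=-\tfrac25\tilde u\cdot\nabla\Phi+o(1),\label{ent}\\
\eps\p_t\tilde u+\nabla\pi=o(1),\qquad\eps\p_t\pi+\tfrac53\dv\tilde u=o(1).\label{wave}
\end{gather}
By \eqref{mom} and \eqref{ent}, the functions $(\tilde u(t),W)$ for $W\in\cV$, and $(\tilde s(t),\psi)$ for $\psi\in C_c^\infty$, are equicontinuous on $I$. Hence $u$ and $\theta$ are weakly continuous in time, and these functions converge uniformly to $(u(t),W)$ and $(\theta(t)+\frac25\Phi(t),\psi)$. By \eqref{true} the same holds for $(u_\eps(t),W)$. This extends to $W\in H^2_\sigma$, since $|(u_\eps(t),W)|\lesssim\|W\|+\eps\|W\|_{L^\infty}$ by \eqref{Y1}.

To pass to the limit in the quadratic terms, spatial compactness allows us to mollify all fields in $x$ at a fixed scale. The mollified fields are bounded together with their $x$-derivatives, and they satisfy \eqref{wave}. Among them, $\curl\tilde u$ and $\tilde s$ converge locally uniformly. Now
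\[
\dv(\tilde u\otimes\tilde u)=\curl\tilde u\times\tilde u+\tfrac12\nabla|\tilde u|^2+\tilde u\dv\tilde u,\qquad\tilde u\tilde\theta=\tilde u(\tilde s-\tfrac25\Phi_\eps)+\tfrac25\pi\tilde u,
\]
and \eqref{wave} gives
\begin{align*}
\tilde u\dv\tilde u&=-\tfrac35\eps\p_t(\pi\tilde u)-\tfrac3{10}\nabla\pi^2+o(1),\\
\dv(\pi\tilde u)&=-\eps\p_t\big(\tfrac3{10}\pi^2+\tfrac12|\tilde u|^2\big)+o(1).
\end{align*}
Thus $\dv(\tilde u\otimes\tilde u)\to\dv(u\otimes u)$ against divergence-free test fields, and $\dv(\tilde u\tilde\theta)\to\dv(u\theta)$. With \eqref{visc} and $-\rho\nabla\Phi=\theta\nabla\Phi+\frac12\nabla\Phi^2$, we obtain \eqref{OB}.

\smallskip\noindent{\bf The budget.}
Any solution $y\in C_w(I;L^2)\cap L^2(I;H^1)$ of $(\p_t+u\cdot\nabla-\kappa\Delta)y\in L^2_{t,x}$ satisfies the energy equality. Indeed $u\cdot\nabla y\in L^1_{t,x}$. So one can mollify the equation, multiply by a bounded Lipschitz truncation of $y^{(r)}$, let $r\to0$, and then remove the truncation. Thus
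\begin{equation}\label{thetaen}
\tfrac54\|\theta(t)\|^2-\tfrac54\|\theta(a)\|^2=-\int_a^t\big\{\tfrac52\kappa\|\nabla\theta\|^2+(\theta,\p_t\Phi)+(\theta\nabla\Phi,u)\big\}\dd s .
\end{equation}
This gives the last assertion of the proposition. From \eqref{modif}, \eqref{true}, \eqref{diss} and \eqref{thetaen},
\begin{equation}\label{upper}
\limsup\tilde\cE_\eps(t)\le\cK(t)+\tfrac54\|\theta(t)\|^2-\tfrac54\|\theta(a)\|^2 .
\end{equation}
For $t=b$ this is \eqref{K2}.

For a lower bound, fix $t$ and put $\xi=W\cdot v+\frac12\psi(|v|^2-5)-\Phi(t)$, with $W\in\cV$ and $\psi\in C_c^\infty(\RR^3_x)$. Since $h(G)\ge h(1+\eps\tilde g)$, Young's inequality with $z=\eps\xi$ gives
\[
\liminf\Big(\eps^{-2}H(F_\eps(t))-\int\la\xi\tilde g(t)\ra\dd x\Big)\ge-\frac12\int\la\xi^2\ra\dd x .
\]
Here $\la\xi^2\ra=|W|^2+\frac52\psi^2+2\psi\Phi+\Phi^2$. Using \eqref{true}, we find
\[
\liminf\tilde\cE_\eps(t)\ge(W,u(t))-\tfrac12\|W\|^2+\tfrac52(\psi,\theta(t))-\tfrac54\|\psi\|^2 .
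\]
The supremum of the right side is $\frac12\|u(t)\|^2+\frac54\|\theta(t)\|^2$. Comparison with \eqref{upper} gives \eqref{K1}, and Proposition \ref{limit} is proved.\qed

\subsection{Proof of Theorem \ref{thm1}}
Only the last assertion remains. Apply Proposition \ref{limit} with $\Phi_0=0$ on the intervals $[1/k,T]$, and take a diagonal subsequence. Since $\cE_\eps(1/k)\le C_Ak^{-1/2}$, the limit solves \eqref{NS} for $t>0$ and satisfies
\[
\tfrac12\|u(t)\|^2+\nu\int_{1/k}^t\|\nabla u\|^2\le C_Ak^{-1/2}+\int_{1/k}^t(f,u).
\]
As $f\in L^1(0,T;L^2)$, letting $k\to\infty$ shows that $u$ is a Leray solution. The convergence in distributions extends up to $t=0$ by \eqref{Y1}.\qed

\section{Construction of Stable Leray Solutions}\label{s4}
\subsection{Linear Problem}
For $U\in\cV$, the linearized Euler operator
\[
L_Uw=-\cP(U\cdot\nabla w+w\cdot\nabla U)
\]
generates a strongly continuous group on each $H^k_\sigma$, $k\ge0$. Let $\mathfrak G$ be the closure, in the operator norm of $H^2_\sigma$, of the set of finite products $e^{L_{U_n}}\cdots e^{L_{U_1}}$ with $U_j\in\cV$. It is closed under multiplication. In this subsection and the next, $b\otimes a$ denotes the operator $w\mapsto(a,w)b$.

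\begin{lemma}\label{lie}
If $K$ is a finite sum of operators $b\otimes a$ with $b\in H^2_\sigma$ and $a\in L^2_\sigma$, then $e^K\in\mathfrak G$.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the set of bounded operators $K$ on $H^2_\sigma$ such that $e^{tK}\in\mathfrak G$ for all $t\in\RR$. By the product formulas for $e^{K+K'}$ and $e^{[K,K']}$, it is a norm closed Lie algebra. Let $\mathcal H=H^2_\sigma\otimes L^2_\sigma$ be the Hilbert space of Hilbert-Schmidt operators from $L^2_\sigma$ to $H^2_\sigma$. We shall prove that $\mathcal H\subset\mathfrak g$.

\smallskip\noindent{\bf Step 1: disjoint supports.}
Let $U,V\in\cV$ have disjoint supports. Outside $\supp V$ only the pressure contributes to $L_Vw$, and
\begin{equation}\label{press}
L_Vw=-2\sum_{i,j}\nabla\p_i\p_j\frac1{4\pi|x|}*(V_iw_j).
\end{equation}
Hence $L_UL_V$, $L_VL_U$ and $K=[L_U,L_V]$ are bounded from $L^2_\sigma$ to every $H^k_\sigma$. In particular, the products of $K$ with $L_U$ or $L_V$, on either side, are bounded on $H^2_\sigma$. On $H^\infty_\sigma$ we have
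\[
e^{sL_U}L_Ve^{-sL_U}=L_V+K_s,\qquad K_s=\int_0^se^{rL_U}Ke^{-rL_U}\dd r=sK+O(s^2),
\]
the error being measured in the operator norm of $H^2_\sigma$. By Duhamel's formula, in the same norm,
\[
e^{sL_U}e^{sL_V}e^{-sL_U}e^{-sL_V}=I+\int_0^se^{r(L_V+K_s)}K_se^{-rL_V}\dd r=I+s^2K+O(s^3).
\]
Take $s=\sqrt{t/n}$, raise to the power $n$ and let $n\to\infty$. This gives $e^{tK}\in\mathfrak G$ for $t>0$. Exchanging $U$ and $V$ gives $t<0$. Thus $[L_U,L_V]\in\mathfrak g$.

\smallskip\noindent{\bf Step 2: distant supports.}
Let $T_k$ be the symmetric traceless matrix with entries $\p_k\p_i\p_j(4\pi|x|)^{-1}$ evaluated at $x=e_3$. Up to nonzero factors, the quadratic forms $T_kp\cdot p$ for $k=1,2,3$ are
\begin{equation}\label{forms}
p_1p_3,\qquad p_2p_3,\qquad2p_3^2-p_1^2-p_2^2 .
\end{equation}
Put $M_k=\cP T_k$, a self-adjoint operator on $L^2_\sigma$ which commutes with translations. Write $V^R=V(\cdot-Re_3)$. For a constant vector $c$ we have $\cP(c\cdot\nabla U)=c\cdot\nabla U$. Expanding the kernel in \eqref{press}, which is odd and homogeneous of degree $-4$, we find for all $U,V\in\cV$, as $R\to\infty$,
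\begin{gather*}
-\tfrac12R^4[L_U,L_{V^R}]=X_R(U,V)+O(R^{-1}),\\
X_R(U,V)=\sum_k\big(\p_kU\otimes M_kV^R+\p_kV^R\otimes M_kU\big).
\end{gather*}
So the distance from $[X_R(U,V),X_R(U',V')]$ to $\mathfrak g$ tends to zero.

Let $c_{kl}(V,V')=(M_kV,\p_lV')=-c_{kl}(V',V)$. Inner products of a translated and an untranslated field tend to zero. Therefore the last commutator equals
\begin{equation}\label{double}
\sum_{k,l}c_{kl}(V,V')\big(\p_kU\otimes M_lU'+\p_kU'\otimes M_lU\big),
\end{equation}
plus the same expression with $(U,U')$ and $(V^R,V'^R)$ exchanged, plus a term tending to zero in norm. The second expression tends to zero weakly in $\mathcal H$. Taking convex combinations (Mazur's lemma), we conclude that \eqref{double} belongs to $\mathfrak g$.

\smallskip\noindent{\bf Step 3: the matrices $c(V,V')$ span $\RR^{3\times3}$.}
Suppose that $\sum m_{kl}c_{kl}(V,V')=0$ for all $V,V'\in\cV$. By Fourier transform, $\sum m_{kl}(T_kp\cdot p)\xi_l=0$ whenever $p\perp\xi$. So the quadratic vector polynomial with components $y_l(p)=\sum_km_{kl}T_kp\cdot p$ is parallel to $p$. Hence $y(p)=(\alpha\cdot p)p$ for some $\alpha\in\RR^3$. Since $y$ is harmonic, $\alpha=0$. Since the forms \eqref{forms} are linearly independent, $m=0$. Consequently,
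\begin{equation}\label{gen}
\p_kU\otimes M_3U'+\p_kU'\otimes M_3U\in\mathfrak g\qquad(U,U'\in\cV,\ k=1,2,3).
\end{equation}

\smallskip\noindent{\bf Step 4: density.}
Let $\Theta\in H^{-2}_\sigma\otimes L^2_\sigma$ be a continuous functional on $\mathcal H$ which annihilates the operators \eqref{gen}. The Fourier transform of the kernel $(I\otimes M_3)\Theta$ is a locally square integrable matrix function $\vartheta(\xi,\eta)$, and
\[
\xi_k\vartheta(\xi,\eta)+\eta_k\vartheta(\eta,\xi)^T=0,\qquad k=1,2,3 .
\]
For almost every $(\xi,\eta)$ the two vectors are linearly independent, so $\vartheta=0$. The symbol of $M_3$ on the plane $\eta^\perp$ has determinant proportional to $(\eta_3^2-2\eta_1^2-2\eta_2^2)/|\eta|^2$, which is nonzero almost everywhere. Thus $\Theta=0$. The closed subspace $\mathfrak g\cap\mathcal H$ is therefore all of $\mathcal H$.
\end{proof}

We use the lemma in the following form. Let $p_i,p'_i\in H^2_\sigma$ and $a_i\in L^2_\sigma$ satisfy $(a_i,p_j)=\delta_{ij}$ and $(a_i,p'_j)=0$ for $1\le i,j\le N$. Then
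\begin{equation}\label{gate}
\mathsf T=I+\sum_i(p'_i-p_i)\otimes a_i\in\mathfrak G,\qquad\mathsf Tp_i=p'_i .
\end{equation}
Indeed, $K=\mathsf T-I$ satisfies $K^2=-K$, so $e^{tK}=I+(1-e^{-t})K\to\mathsf T$ as $t\to\infty$.

\subsection{Nonlinear Problem}
Elements of $\mathfrak G$ are realized by strong forces acting for a short time.

\begin{lemma}\label{fast}
Let $\mathsf T\in\mathfrak G$, $\alpha>0$, and let $\mathcal B$ be a ball in $H^5_\sigma$. There are $\tau>0$ and a force in $C_c^\infty((0,\tau)\times\RR^3)$ such that the time $\tau$ map $\Gamma$ of \eqref{NS} is defined on $\mathcal B$, and
\[
\|\Gamma(w)-\mathsf Tw\|_{H^2}+\|D\Gamma(w)-\mathsf T\|_{H^4_\sigma\to H^2_\sigma}\le\alpha,\qquad w\in\mathcal B .
\]
\end{lemma}

\begin{proof}
We may assume $\mathsf T=e^{L_{U_n}}\cdots e^{L_{U_1}}$. Let $U(s)=\sum\chi_j(s)U_j$, where the $\chi_j\in C_c^\infty(0,1)$ have integral $1$ and successive disjoint supports. Then $\mathsf T$ is the time one map of $\p_sw=L_{U(s)}w$. Put $U^\tau(t)=\tau^{-1}U(t/\tau)$, and take the force $\p_tU^\tau+U^\tau\cdot\nabla U^\tau-\nu\Delta U^\tau$. With $s=t/\tau$, the solutions of \eqref{NS} are $U^\tau+w$, where
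\[
\p_sw=L_{U(s)}w+\tau\big(\nu\Delta w-\cP(w\cdot\nabla w)\big).
\]
The energy estimate $\p_s\|w\|_{H^5}^2\le C\|w\|_{H^5}^2+C\tau\|w\|_{H^5}^3$ bounds $w$ in $H^5$ on $[0,1]$, uniformly for data in $\mathcal B$ and small $\tau$. Likewise, the linearized flow is uniformly bounded on $H^4_\sigma$. In both equations the terms carrying the factor $\tau$ are thus $O(\tau)$ in $H^2$. Duhamel's formula concludes the proof.
\end{proof}

For $t_*>0$, let $\cS$ be the time $t_*$ map of the unforced equations \eqref{NS}, on a small ball $\mathcal O$ about $0$ in $H^2_\sigma$. By the standard small data theory and parabolic smoothing, $\cS$ is bounded and analytic from $\mathcal O$ to each $H^k_\sigma$. Its derivative $D\cS(w)$ extends to an operator from $L^2_\sigma$ to $H^k_\sigma$, which is bounded and norm continuous in $w\in\mathcal O$.

\begin{lemma}\label{sensor}
There are $t_*>0$, a field $Z\in\mathcal O$ with compactly supported Fourier transform, and a field $a\in L^2_\sigma$ whose Fourier transform vanishes near $0$, such that
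\[
(a,\cS(Z))=1,\qquad(a,D\cS(Z)Z)=(a,D\cS(0)Z)=0 .
\]
\end{lemma}

\begin{proof}
The admissible fields $a$ form a dense subspace of $L^2_\sigma$. So it suffices to make $\cS(Z)$, $D\cS(Z)Z$ and $D\cS(0)Z$ linearly independent.

Let $Q(y,z)=-\frac12\cP(y\cdot\nabla z+z\cdot\nabla y)$. Choose $Y_1\in L^2_\sigma$ with compactly supported Fourier transform and $Y_2=Q(Y_1,Y_1)\neq0$. Let $Y_3=Q(Y_1,Y_2)$. Differentiating the identity $(Q(y,y),y)=0$ gives $2(Y_3,Y_1)=-\|Y_2\|^2$, so $Y_3\ne0$. Put $Z_0=\sum_{j=1}^3jY_1(\cdot-jRe_3)$. As $R\to\infty$, the fields
\begin{equation}\label{three}
Z_0,\qquad Q(Z_0,Z_0),\qquad Q(Z_0,Q(Z_0,Z_0))
\end{equation}
differ from $\sum_jj^nY_n(\cdot-jRe_3)$, $n=1,2,3$, by terms tending to zero in $L^2$. The matrix $(j^n)$ is invertible, so the Gram matrix of \eqref{three} has an invertible limit. Fix $R$ for which these fields are independent.

Write $y(s)=\cS(sZ_0)=sv_1+s^2v_2+s^3v_3+\cdots$. By Picard iteration, $v_1$, $t_*^{-1}v_2$ and $t_*^{-2}v_3$ tend to the fields \eqref{three} as $t_*\to0$. Fix $t_*$ for which $v_1,v_2,v_3$ are independent. Then
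\[
y'(0)\wedge y(s)\wedge y'(s)=s^4\,v_1\wedge v_2\wedge v_3+O(s^5),
\]
and $Z=sZ_0$ works for small $s>0$.
\end{proof}

\begin{proposition}\label{fluid}
For every $N$ there are $\Lambda\ge16$, a critical force $f_0$ on $(0,\infty)$ which vanishes near $t=1$, and solutions $u^1,\dots,u^N\in C^\infty((0,\infty);H^\infty_\sigma)$ of \eqref{NS} with force $f_0$, such that:

{\rm(i)} $f_0,u^1,\dots,u^N$ are self-similar with ratio $\Lambda$;

{\rm(ii)} $u^1(1),\dots,u^N(1)$ are linearly independent;

{\rm(iii)} the linearized flow along each $u^i$, from time $1$ to time $\Lambda^2$, has norm at most $\frac14\sqrt\Lambda$ on $L^2_\sigma$.
\end{proposition}

\begin{proof}
Let $Z_i=Z(\cdot-iRe_3)$, with $Z$ and $a$ from Lemma \ref{sensor}. For large $R$ the $Z_i$ are independent, and there are linear combinations $a_i$ of the translates $a(\cdot-jRe_3)$ such that
\[
(a_i,\cS(Z_j))=\delta_{ij},\qquad\|a_i-a(\cdot-iRe_3)\|\to0\quad(R\to\infty).
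\]
If $l\ne j$, the energy estimate gives $\|D\cS(Z_j)Z_l-D\cS(0)Z_l\|\to0$, because the coupling term is a product of two fields that move apart. Hence $(a_i,D\cS(Z_j)Z_l)\to0$ for all $i,j,l$. We can thus fix $R$ so that the operators
\[
J_j=\sum_iZ_i\otimes D\cS(Z_j)^*a_i
\]
satisfy $\|J_j^2\|_{L^2\to L^2}\le\frac1{16}$.

For $\Lambda_0\ge4$ let $\cR w=\Lambda_0w(\Lambda_0\,\cdot)$, so that $\|\cR w\|=\Lambda_0^{-1/2}\|w\|$. If $\Lambda_0$ is large, then $(a_i,\cR^{-1}Z_j)=0$, since the Fourier supports are disjoint. Let $\mathsf T$ be given by \eqref{gate} with $p_i=\cS(Z_i)$ and $p'_i=\cR^{-1}Z_i$. The map $\cM_0=\cR\mathsf T\cS$ fixes every $Z_j$, and
\[
D\cM_0(Z_j)=J_j+\cR\Big(I-\sum_i\cS(Z_i)\otimes a_i\Big)D\cS(Z_j).
\]
The last term has norm $O(\Lambda_0^{-1/2})$ on $L^2_\sigma$. Fix $\Lambda_0$ so large that $\|D\cM_0(Z_j)^2\|_{L^2\to L^2}\le\frac18$. Then $I-D\cM_0(Z_j)$ is invertible on $L^2_\sigma$. It is also invertible on $H^2_\sigma$, because $D\cM_0(Z_j)$ maps $L^2_\sigma$ to $H^2_\sigma$.

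Let $\Gamma$ be given by Lemma \ref{fast} with $\mathcal B\supset\cS(\mathcal O)$, and put $\cM=\cR\Gamma\cS$. As $\alpha\to0$, we have $\cM\to\cM_0$ in $H^2$, and $D\cM\to D\cM_0$ in the norm of operators from $L^2_\sigma$ to $H^2_\sigma$, uniformly on $\mathcal O$. Given a sufficiently small closed $H^2$ ball about $Z_j$, the map
\[
w\mapsto w+(I-D\cM_0(Z_j))^{-1}(\cM(w)-w)
\]
is therefore a contraction of this ball once $\alpha$ is small. So we can fix $\alpha$ such that $\cM$ has linearly independent fixed points $Z_j^*$ with
\begin{equation}\label{contr}
\|D\cM(Z_j^*)^2\|_{L^2\to L^2}\le\tfrac14 .
\end{equation}
They belong to $H^\infty_\sigma$, since $\cS$ is smoothing and $\Gamma$ propagates regularity.

Define $t_0$ by $(\Lambda_0^2-1)t_0=t_*+\tau$. On $[t_0,\Lambda_0^2t_0]$, let $f_0$ vanish for a time $t_*$ and then equal the force of Lemma \ref{fast}. Let $u^j$ be the solution with $u^j(t_0)=Z_j^*$. Then $\cR u^j(\Lambda_0^2t_0)=u^j(t_0)$. Hence $f_0$ and $u^j$ extend to a smooth force and a smooth solution on $(0,\infty)$, self-similar with ratio $\Lambda_0$. The force is critical by self-similarity. Put $\Lambda=\Lambda_0^2$. The linearized flow from $t_0$ to $\Lambda^2t_0$ is $\cR^{-2}D\cM(Z_j^*)^2$, which has norm at most $\frac14\sqrt\Lambda$ by \eqref{contr}. It remains to rescale so that $t_0=1$.
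\end{proof}

By self-similarity $\|u^i(t)\|^2\lesssim\sqrt t$. So the $u^i$ are Leray solutions, and they satisfy the energy equality. This recovers the theorem of \cite{ABC}. The additional property that we need is (iii).

\subsection{Stability among Weak Solutions}
Call $(u,\cK)$ an \emph{energy pair} on $I$ for the force $f$ if $u\in C_w(I;L^2_\sigma)\cap L^2(I;H^1)$ is a weak solution of \eqref{NS}, $\cK$ is absolutely continuous, and
\[
\cK'=(f,u)-\nu\|\nabla u\|^2,\qquad\cK\ge\tfrac12\|u\|^2 .
\]
Proposition \ref{limit} produces energy pairs for the force $f+\theta\nabla\Phi$. Let $V\in C^\infty(I;H^\infty_\sigma)$ solve \eqref{NS} with a force $\bar f$, and put
\[
z=u-V,\qquad d_V=\cK-(u,V)+\tfrac12\|V\|^2\ge\tfrac12\|z\|^2 .
\]
Testing the equation of $u$ with $V$ gives the identity
\begin{equation}\label{rel}
d_V'+\nu\|\nabla z\|^2=-(z\cdot\nabla V,z)+(f-\bar f,z).
\end{equation}
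We write $d^i$ for $d_V$ when $V=u^i$.

\begin{lemma}\label{trap}
There is $r>0$ such that every energy pair on $[1,\Lambda^2]$ for the force $f_0$ with $d^i(1)\le r$ satisfies $d^i(\Lambda^2)\le\frac12\Lambda\,d^i(1)$.
\end{lemma}

By rescaling, once $d^i(t)/\sqrt t\le r$ at some time $t=\Lambda^{2j}$, $j\in\mathbb Z$, this quantity is at least halved at each of the following such times.

\begin{proof}
Let $d=d^i$ and $d_1=d(1)$. By \eqref{rel} and Gronwall's lemma, $\sup d+\int\|\nabla z\|^2\lesssim d_1$. Also $d(t_1)\le2d_1$ for some $t_1\in(1,\Lambda^2)$ which depends only on $u^i$.

Let $y$ solve the equation linearized along $u^i$, with $y(1)=z(1)$. Then $z-y$ solves the same equation with zero datum and source $-\cP(z\cdot\nabla z)$. The adjoint equation with a source in $L^2_{t,x}$ has a solution in $L^2_tH^2_x$, whose gradient lies in $L^2_tL^6_x$. By duality,
\[
\|z-y\|_{L^2_{t,x}}\lesssim\big\||z|^2\big\|_{L^2_tL^{6/5}_x}\lesssim d_1 .
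\]
By parabolic smoothing, $\|y\|_{L^2(t_1,\Lambda^2;H^2)}\lesssim\sqrt{d_1}$. Compare \eqref{rel} on $[t_1,\Lambda^2]$ with the energy identity of $y$, using $\|\nabla z\|^2\ge\|\nabla y\|^2-2(\Delta y,z-y)$. This gives
\[
d(\Lambda^2)-d(t_1)\le\tfrac12\|y(\Lambda^2)\|^2-\tfrac12\|y(t_1)\|^2+Cd_1^{3/2}.
\]
By Proposition \ref{fluid}(iii), $d(\Lambda^2)\le(2+\frac1{16}\Lambda+C\sqrt r)\,d_1$. Since $\Lambda\ge16$, the lemma follows for small $r$.
\end{proof}

\section{Failure of the Navier-Stokes Limit}\label{s5}

Let $f_0$, $u^i$, $\Lambda$ and $r$ be as in Section \ref{s4}. Let $A_0$ be a size of $f_0$, and let $C_0=C'_{A_0}$ be the constant of Proposition \ref{entropy}. Fix $\Lambda_1=\Lambda^J$, with an integer $J\ge1$, such that
\begin{equation}\label{L1}
\tfrac12r\Lambda_1\ge4C_0+4,
\end{equation}
and put $I_1=[1,\Lambda_1^2]$.

\subsection{Selection by Buoyancy}
A travelling potential wave produces a mean buoyancy force, because heat conduction shifts the phase of the temperature. We use this force to cancel $f_0$ on $I_1$, and then to drive the fluid to $u^i$.

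\begin{lemma}\label{write}
For each $i$ there is $\Phi^i\in C_c^\infty((1,\Lambda_1^2)\times\RR^3)$ with the following property. If $(u,\theta,\cK)$ is given by Proposition \ref{limit} on $I_1$, with $f=f_0$, $\Phi=\Phi^i$ and $\cK(1)\le C_0$, then
\[
d^i(\Lambda_1^2)+\tfrac54\big(\|\theta(\Lambda_1^2)\|^2-\|\theta(1)\|^2\big)\le\tfrac12r\Lambda_1 .
\]
\end{lemma}

\begin{proof}
Choose $W\in\cV$ with $\|W-u^i(\Lambda_1^2)\|\le1$. Let $V=\chi(t)W$, where $\chi$ is smooth, $\chi(1)=0$, $\chi(\Lambda_1^2)=1$, and $\int_{I_1}\|\nabla V\|_{L^\infty}\dd t\le\frac14$. Put $\bar f=\p_tV+V\cdot\nabla V-\nu\Delta V$. Given $\alpha\in(0,1)$, choose $f_1\in C_c^\infty((1,\Lambda_1^2)\times\RR^3)$ with $\|f_0+f_1-\bar f\|_{L^2_{t,x}}\le\alpha$.

Let $\xi_j=e_j$ and $\xi_{j+3}=-2e_j$ for $j=1,2,3$. There are scalar functions $b_j\in C_c^\infty((1,\Lambda_1^2)\times\RR^3)$ with
\[
\frac5{4\kappa}\sum_{j=1}^6b_j^2|\xi_j|^2\xi_j=f_1 .
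\]
Indeed, take $b_{j+3}=C\chi_1$ and $b_j=\chi_1(8C^2+\frac{4\kappa}5f_1\cdot e_j)^{1/2}$, where $\chi_1$ is a cutoff equal to $1$ on $\supp f_1$ and $C$ is large. For large $k$ put
\begin{gather*}
\psi_j=k\,\xi_j\cdot x-k^2t,\qquad\varphi=k^{-5/2}\sum_jb_j\cos\psi_j,\\
\Phi=-\frac5{2\kappa}(\p_t-\kappa\Delta)\varphi,\qquad s_0=\Delta\varphi .
\end{gather*}
Then $|\Phi|+|s_0|\le C_\alpha k^{-1/2}$, and $(\p_t-\kappa\Delta)s_0=-\frac{2\kappa}5\Delta\Phi$. Moreover,
\[
s_0\nabla\Phi-\tfrac54\nabla s_0^2=-\frac5{2\kappa}\Delta\varphi\,\nabla\p_t\varphi=\frac5{2\kappa}\sum_{j,l}b_jb_l|\xi_j|^2\xi_l\cos\psi_j\cos\psi_l+O(k^{-1}).
\]
Since $\xi_j\pm\xi_l\ne0$ for $j\ne l$, the right side is $f_1+O(k^{-1})$ in $L^\infty(I_1;H^{-1})$.

Let $(u,\theta,\cK)$ be as in the statement, for this potential $\Phi$. By \eqref{OB}, the function $s_1=\theta+\frac25\Phi-s_0$ solves
\[
(\p_t+u\cdot\nabla-\kappa\Delta)s_1=-\dv(s_0u),
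\]
and $s_1=\theta$ at both ends of $I_1$. Let $X=\sup_{I_1}d_V$, so that $\|u\|^2\lesssim1+X$. Here and below, constants not marked with $\alpha$ are independent of $\alpha$, $k$ and the solution. The energy equality for $s_1$ gives
\begin{equation}\label{s1}
\|\theta(\Lambda_1^2)\|^2+\kappa\int_{I_1}\|\nabla s_1\|^2\le\|\theta(1)\|^2+C_\alpha k^{-1}(1+X),
\end{equation}
and $\|\theta(1)\|^2\le C_0$ by \eqref{K1}. Up to a gradient, $\theta\nabla\Phi=s_0\nabla\Phi-\Phi\nabla s_1$. Hence
\[
\|\cP(f_0+\theta\nabla\Phi-\bar f)\|_{L^2(I_1;H^{-1})}\le\alpha+C_\alpha k^{-1/2}(1+X)^{1/2}\le2\alpha(1+X)^{1/2},
\]
if $k$ is large in terms of $\alpha$. Since $d_V(1)=\cK(1)$, \eqref{rel} now yields
\[
X\le C_0+\tfrac12X+C\alpha(1+X).
\]
Fix $\alpha$ so small that this forces $X\le2C_0+1$. Then fix $k$ so large that \eqref{s1} also gives $\frac54(\|\theta(\Lambda_1^2)\|^2-\|\theta(1)\|^2)\le1$, and let $\Phi^i=\Phi$. Finally, since $\cK\ge\frac12\|u\|^2$,
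\[
d^i(\Lambda_1^2)\le2d_V(\Lambda_1^2)+\|W-u^i(\Lambda_1^2)\|^2\le4C_0+3 .
\]
The lemma follows from \eqref{L1}.
\end{proof}

\subsection{Return to the Boltzmann Equation}
For a renormalized solution with a budget, define
\[
d^i_\eps(t)=\cE_\eps(t)-(u_\eps(t),u^i(t))+\tfrac12\|u^i(t)\|^2 .
\]

\begin{lemma}\label{kinetic}
There are $\eps_0,c_0\in(0,\frac12)$ with the following property. Let $\eps\le2\eps_0$, and let $F$ be a renormalized solution on $I_1$, with a budget, for the force $f_0-\eps^{-1}c\nabla\Phi^j$. Then $d^i_\eps(\Lambda_1^2)\le r\Lambda_1$ in each of the two cases

{\rm(a)} $i=j$, $|c-1|\le c_0$ and $\cE_\eps(1)\le C_0$;

{\rm(b)} $|c|\le c_0$ and $d^i_\eps(1)\le r$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $i,j$ fixed, $\eps\to0$, and $c\to1$ in case (a) or $c\to0$ in case (b). In case (b), \eqref{Y1} gives $\cE_\eps(1)\le r+C\cE_\eps(1)^{1/2}+C\eps\cE_\eps(1)$. So $\cE_\eps(1)$ is bounded in both cases, and Proposition \ref{limit} applies. Along a subsequence, $d^i_\eps(1)\to d^i(1)$ and
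\[
\limsup d^i_\eps(\Lambda_1^2)\le d^i(\Lambda_1^2)+\tfrac54\big(\|\theta(\Lambda_1^2)\|^2-\|\theta(1)\|^2\big).
\]
In case (a) the right side is at most $\frac12r\Lambda_1$, by Lemma \ref{write}. In case (b) we have $\Phi=0$, so the last term is nonpositive, and $J$ applications of Lemma \ref{trap} give the same bound. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

\noindent{\bf The final states.}
Put $p_i=u^i(1)$. Choose $p'_i\in\cV$ with $\|p'_i-W_i\|<\delta/2$, such that the $2N$ fields $p_i,p'_i$ are linearly independent. By \eqref{gate} and Lemma \ref{fast}, a smooth force supported in $1<t<1+\tau$ takes each $p_i$ to within $\delta/2$ of $p'_i$. Let $T=1+\tau$. We replace $f_0$ on $[1,T]$ by this force, and continue the $u^i$ accordingly. Then $\|u^i(T)-W_i\|<\delta$. Nothing is changed for $t\le1$.

\smallskip\noindent{\bf The force.}
Let $\lambda=\Lambda_1^{-K}$, with an integer $K\ge2$, and put
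\[
\Psi(t,x)=\frac1{\eps_0}\sum_{n\ge1}\lambda^{-2n}\,\Phi^{\omega_n}\Big(\frac t{\lambda^{2n}},\frac x{\lambda^n}\Big),\qquad f=f_0-\nabla\Psi .
\]
The $n$th term is supported in the time interval $\lambda^{2n}I_1$, and these intervals are disjoint. By the scale invariance of \eqref{crit}, $f$ is critical, with a size $A$ independent of $K$ and $\omega$. Also $\|\nabla\Psi\|_{L^1L^2}\le C\sum_{n\ge1}\lambda^{n/2}$. We fix $K$, independently of $\omega$, so large that
\begin{equation}\label{K}
\|\nabla\Psi\|_{L^1L^2}<\delta,\qquad2\lambda\le c_0,\qquad C_A(\Lambda_1^2\lambda^2)^{1/4}\le1 .
\end{equation}

\smallskip\noindent{\bf Entering the basin.}
Let $\eps=c\,\eps_0\lambda^n$ with $|c-1|\le c_0$, let $F$ be any solution of \eqref{BE}, and let $i=\omega_n$. Rescale by $\lambda^n$. The new Knudsen number is $\eps'=c\eps_0\le2\eps_0$. The new force has size $A$, and it equals the self-similar force $f_0$ for $\Lambda_1^2\lambda^2\le t\le1$. By \eqref{K} and Proposition \ref{entropy}, the new budget at time $1$ is at most $C_0$. On $I_1$ the new force is $f_0-(\eps')^{-1}c\nabla\Phi^i$. So Lemma \ref{kinetic}(a) applies. In the original variables it says that
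\begin{equation}\label{chain}
d^i_\eps(\Lambda_1^{-2j})\le r\Lambda_1^{-j}
\end{equation}
for $j=Kn-1$.

\smallskip\noindent{\bf Staying in the basin.}
Suppose that \eqref{chain} holds for some $j$ with $1\le j<Kn$, and rescale by $\Lambda_1^{-j}$. The new Knudsen number $\eps'$ is at most $2\eps_0$. If $K$ does not divide $j$, the new force on $I_1$ is $f_0$. If $j=Km$, it is
\[
f_0-(\eps')^{-1}c\lambda^{n-m}\nabla\Phi^{\omega_m},\qquad\text{where }c\lambda^{n-m}\le2\lambda\le c_0 .
\]
In both cases Lemma \ref{kinetic}(b) gives \eqref{chain} for $j-1$. Hence \eqref{chain} holds for all $0\le j<Kn$.

\smallskip\noindent{\bf Convergence.}
Let $\eps_n$ and $F_n$ be as in the theorem, and fix $t\in(0,T]$. It suffices to consider a subsequence on which $\omega_n=i$ is constant. Fix an integer $l\ge0$ with $\Lambda^{-2l}<t$. For $j>l$, apply Proposition \ref{limit} on $[\Lambda_1^{-2j},t]$, with $\Phi_0=0$ and with the force $f$, which is smooth there. Every subsequence has a further subsequence that yields an energy pair for $f$. This is also an energy pair for $f_0$, because $f-f_0$ is a gradient. By \eqref{chain}, it satisfies $d^i(\Lambda_1^{-2j})\le r\Lambda_1^{-j}$. Lemma \ref{trap} gives
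\[
d^i(\Lambda^{-2l})\le2^{l-Jj}r\Lambda^{-l}.
\]
Then \eqref{rel} and Gronwall's lemma give $d^i(t)\le C_t2^{-Jj}$, with $C_t$ independent of $j$ and of the subsequence. By \eqref{K2}, $\limsup d^i_{\eps_n}(t)\le C_t2^{-Jj}$. Since $j$ is arbitrary, this upper limit is at most zero.

Finally, a direct computation shows that
\[
0\le\eps^{-2}H\big(F\,|\,\mu(v-\eps u^i)\big)=d^i_\eps+\frac\eps2\int\rho_\eps|u^i|^2\dd x .
\]
The last term tends to zero by \eqref{Y1} and Theorem \ref{thm1}. This proves the first limit in \eqref{conv}. The last inequality of \eqref{Y2}, applied after a translation in $v$, bounds $\int|u_\eps-\la G\ra u^i|^2/\la G\ra\dd x$ by twice the same scaled relative entropy. Since $\la G\ra\to1$ in $L^1_{loc}$, the second limit follows. It also holds in $L^1_{loc}((0,T]\times\RR^3)$, by dominated convergence. As the $u^i$ are distinct, $u_{\eps_n}$ has no limit unless $(\omega_n)$ is eventually constant. Theorem \ref{thm2} is proved.\qed

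\end{document}
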